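\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\M}{\mathfrak{M}}
\newcommand{\N}{\mathfrak{N}}
\newcommand{\al}{\boldsymbol{\alpha}}
\newcommand{\bet}{\boldsymbol{\beta}}
\newcommand{\ka}{\boldsymbol{\kappa}}
\newcommand{\vxi}{\boldsymbol{\xi}}
\newcommand{\va}{\mathbf{a}}
\newcommand{\vb}{\mathbf{b}}
\newcommand{\ve}{\mathbf{e}}
\newcommand{\vh}{\mathbf{h}}
\newcommand{\vt}{\mathbf{t}}
\newcommand{\vu}{\mathbf{u}}
\newcommand{\vx}{\mathbf{x}}
\newcommand{\vy}{\mathbf{y}}
\newcommand{\vz}{\mathbf{z}}
\newcommand{\vF}{\mathbf{F}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\meas}{meas}
\begin{document}
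\title[A linear rank condition on the rational pencil]{Systems of forms with a linear rank condition on the rational pencil}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Given $r$ integer forms of degree $d\ge2$, let $K$ be the least codimension of the singular locus of a non-trivial rational linear combination of them. Dietmann and Schindler obtained the Hardy--Littlewood asymptotic formula for their common integer zeros when $K>r(r+1)(d-1)2^{d-1}$. We prove that
\[
 K>4r(d-1)2^{d-1}
\]
suffices. Linear growth in $r$ is best possible, and nothing is assumed about real or complex linear combinations. For large $d$ we weaken the condition further to
\[
 K>(3d+10\log_2d+50)\,2^{d-2}r,
\]
which for $d\ge124$ is less than $r$ times Birch's bound for a single form. We also obtain linear bounds in terms of Schmidt's $h$-invariant: for $r$ cubic forms, $h$-invariant greater than $32r$ throughout the rational pencil is enough.
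\end{abstract}
\maketitle

\section{Introduction}
Consider forms $F_1,\ldots,F_r\in\Z[X_1,\ldots,X_s]$ of degree $d\ge2$. Fix a box $\B\subset[-1,1]^s$ of positive volume with sides parallel to the axes, and write $\varrho(P)$ for the number of common integer zeros of the $F_i$ in $P\B$. We are interested in the Hardy--Littlewood formula
\begin{equation}\label{HL}
 \varrho(P)=\mathfrak{J}\mathfrak{S}P^{s-rd}+O(P^{s-rd-\delta}),
\end{equation}
in which $\delta>0$, $\mathfrak{J}$ is the singular integral and $\mathfrak{S}$ is the singular series. Birch \cite{B} proved \eqref{HL} when the locus $V^*$ on which the Jacobian matrix has rank less than $r$ has codimension greater than $r(r+1)(d-1)2^{d-1}$. Dietmann \cite{D} and Schindler \cite{Schindler} found that only the rational pencil matters. Put
\[
 V_\va^*=\{\vx\in\C^s:\nabla(a_1F_1+\ldots+a_rF_r)(\vx)=\mathbf0\},\qquad
 K=s-\max_{\va\in\Z^r\setminus\{\mathbf0\}}\dim V_\va^*.
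\]
Their theorem gives \eqref{HL} as soon as
\begin{equation}\label{DS}
 K>r(r+1)(d-1)2^{d-1}.
\end{equation}

Bounds linear in $r$ have since been found under stronger geometric hypotheses. Rydin Myerson treated quadratic forms whose \emph{real} pencil has rank greater than $8r$ \cite{RM1}, smooth complete intersections of cubics with $s\ge25r$ \cite{RM2}, and systems of any degree in general position with $s>d2^dr+r$ \cite{RM3}. For smooth complete intersections of quadrics, Kim and Yeon \cite{KY} have reached $s\ge4r+1$. See also Dietmann and Wooley \cite{DW}, who apply Rydin Myerson's method to semistable cubic systems in about $24r^2$ variables.

The rational pencil can be much less singular than the real one. Take a non-singular form over a number field of degree $r$, and express it in an integral basis. This gives $r$ forms over $\Z$ with $K=s$, whose real pencil contains a member depending on at most $2s/r$ linear forms. Thus passing to the real pencil may cost a factor of order $r$, which is all that those results gain. Our first theorem shows that the rational pencil suffices nevertheless.

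\begin{theorem}\label{linear}
Let $d\ge2$, and suppose that
\[
 K>4r(d-1)2^{d-1}.
\]
Then $\mathfrak{J}$ and $\mathfrak{S}$ converge absolutely, and \eqref{HL} holds for some $\delta>0$.
\end{theorem}

This improves on \eqref{DS} for all $r\ge4$, and the order of growth in $r$ is optimal. To see the latter, apply the construction above to
\[
 X_1^d+\ldots+X_{d-1}^d-Y_1^d-\ldots-Y_{d-1}^d.
\]
Here $K=s=(2d-2)r$. For $\B=[-1,1]^s$ the zeros with $X_i=Y_i$ give $\varrho(P)\gg P^{(d-1)r}$, whereas $s-rd=(d-2)r$. Hence \eqref{HL} fails.

It is natural to ask whether $4r$ can be replaced by $2r$, so that each form would cost no more than a single form does in Birch's theorem. For the systems just constructed from one form over a number field, this is the bound in Skinner's theorem \cite{Sk}. In large degree we can go below it for all systems.

\begin{theorem}\label{large}
Let $d\ge21$. The conclusions of Theorem \ref{linear} hold whenever
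\[
 K>(3d+10\log_2d+50)\,2^{d-2}r.
\]
\end{theorem}

Thus the factor $r(r+1)$ in \eqref{DS} becomes $(\frac32+o(1))r$ as $d\to\infty$, uniformly in $r$. For $d\ge124$ the bound is smaller than $(d-1)2^dr$. It then improves on \eqref{DS} for every $r\ge1$. It also improves on the number of variables in \cite{RM3}, since $K\ge s-r+1$ for a smooth complete intersection (see \cite[Lemma 1.1]{RM1}). We have not reached $(d-1)2^dr$ for $d\le123$, and our bounds remain exponential in $d$. For refinements of Birch's theorem that are specific to $r=1$, we refer to \cite{BP} and \cite{DiW}.

Since our conditions involve only the ratio $K/r$, they pass unchanged to number fields, where \cite{Sk} has a bound quadratic in $r$.

\begin{corollary}
Let $k$ be a number field with integral basis $\omega_1,\ldots,\omega_n$, and let $G_1,\ldots,G_r$ be forms of degree $d$ over $\mathcal O_k$. Suppose that all their non-trivial $k$-linear combinations have singular locus of codimension at least $K$, where $K$ satisfies the hypothesis of Theorem \ref{linear} or of Theorem \ref{large}. Then the Hardy--Littlewood formula holds for the common zeros over $\mathcal O_k$, counted by their coordinates in this basis.
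\end{corollary}
\begin{proof}
These are the zeros of the $nr$ integer forms $\operatorname{Tr}_{k/\Q}(\omega_jG_i)$. A non-trivial rational combination of these forms is the trace of a non-trivial $k$-linear combination $G$ of the $G_i$. Over $\C$ it is equivalent to the sum of the $n$ conjugates of $G$ in separate variables, so its singular locus has codimension at least $nK$.
\end{proof}

The proof of Theorem \ref{linear} also applies to Schmidt's formulation \cite{S}. The $h$-invariant $h(F)$ of a rational form $F$ is the least number of products of two rational forms of positive degree that add up to $F$. Let $\varphi$ be the function from \cite{S}, which satisfies $\varphi(2)=\varphi(3)=1$, $\varphi(4)=3$, $\varphi(5)=13$ and $\varphi(d)<(\log2)^{-d}d!$.

\begin{theorem}\label{hinv}
The conclusions of Theorem \ref{linear} hold if every non-trivial rational linear combination of $F_1,\ldots,F_r$ has $h$-invariant greater than $4r\varphi(d)(d-1)2^{d-1}$. For cubic forms this bound is $32r$.
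\end{theorem}

In \cite{D} and \cite{Schindler} the corresponding bounds have $r(r+1)$ in place of $4r$.

We use the circle method. As in the work of Bentkus and G\"otze \cite{BG}, M\"uller \cite{Mu} and Rydin Myerson \cite{RM1}, we show that the exponential sum cannot be large at both $\al$ and $\al+\bet$ for suitable $\bet$. The new point is to take only $\bet=\va/q$, for one large denominator $q$. Such $\bet$ involve only the rational pencil, and there are enough of them to bound the measure of the large values by Blichfeldt's argument with disjoint translates. This proves Theorems \ref{linear} and \ref{hinv} in sections \ref{secweyl} and \ref{seclinear}.

Theorem \ref{large} occupies sections \ref{secbox} and \ref{seclarge}, and exploits cancellation in the integral over $\al$. We apply the $q$-analogue of van der Corput's method to periodic weights, as Heath-Brown \cite{HB} and Marmon \cite{Ma} did for congruence conditions, and use shifts of unequal lengths as in \cite{BP}. This saves a square root on product sets of frequencies. A simple partition, in the spirit of Kleitman and Winston \cite{KW}, reduces the problem to such sets.

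\section{Weyl's inequality and rational translates}\label{secweyl}
We write $\al\cdot\vF=\alpha_1F_1+\ldots+\alpha_rF_r$, $e(t)=e^{2\pi it}$ and $\T=\R/\Z$. The maximum norm is $|\cdot|$, the distance to the nearest integer is $\|\cdot\|$, and $\ve_j$ is the $j$th unit vector. Boxes have sides parallel to the axes, and sums over a box run over its integer points. The parameter $P$ is large. Statements containing $\eps$ hold for every $\eps>0$, and $\delta$ is a positive constant that may vary. Implied constants may depend on the forms, on $\B$ and on fixed exponents such as $\eps$, but on nothing else.

We normalise the exponential sum as
\[
 S(\al)=P^{-s}\sum_{\vx\in P\B}e(\al\cdot\vF(\vx)),\qquad\text{so that}\qquad
 \varrho(P)=P^s\int_{\T^r}S(\al)\,d\al.
\]
Let $\Gamma_{\al}$ be the symmetric $d$-linear form with $\Gamma_{\al}(\vx,\ldots,\vx)=d!\,\al\cdot\vF(\vx)$. For $\va\in\Z^r$ the form $\Gamma_\va$ has integer coefficients. We fix $c>0$ such that always
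\begin{equation}\label{size}
 |\Gamma_\va(\vx_1,\ldots,\vx_{d-1},\ve_j)|\le(2c)^{-1}|\va|\,|\vx_1|\cdots|\vx_{d-1}|.
\end{equation}

\begin{lemma}\label{weyl}
Let $2\le k\le d$ and $1\le H\le P$. Let $g$ be a real polynomial in $s$ variables of degree at most $k$, whose part of degree $k$ is $\Lambda(\vx,\ldots,\vx)/k!$ with $\Lambda$ symmetric and $k$-linear. Let $N$ be the number of $\vx_1,\ldots,\vx_{k-1}\in\Z^s$ with $|\vx_i|\le H$ and
\[
 \|\Lambda(\vx_1,\ldots,\vx_{k-1},\ve_j)\|<H^{k-1}P^{-k}\qquad(1\le j\le s).
\]
Then for any box $\mathcal C$ with sides of length $O(P)$ we have, uniformly in $g$,
\[
 \Big|P^{-s}\sum_{\vx\in\mathcal C}e(g(\vx))\Big|^{2^{k-1}}\ll P^\eps H^{-(k-1)s}N.
\]
\end{lemma}
\begin{proof}
This is Weyl differencing followed by Davenport's shrinking lemma; see \cite[Lemmas 2.1--2.4]{B}, after cutting $\mathcal C$ into $O(1)$ boxes with sides at most $P$. The differencing removes the terms of lower degree.
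\end{proof}

For a $k$-linear form $\Lambda$ on $\C^s$, let $Z(\Lambda)\subset\C^{(k-1)s}$ be the variety given by $\Lambda(\vx_1,\ldots,\vx_{k-1},\ve_j)=0$ for $1\le j\le s$. Write $\rk\Lambda$ for its codimension.

\begin{lemma}\label{geometry}
Let $2\le k\le d$ and $H\ge1$. The following hold uniformly in $\Lambda$.
\begin{itemize}
\item[(i)] $Z(\Lambda)$ has $O(H^{(k-1)s-\rk\Lambda})$ integer points of norm at most $H$.
\item[(ii)] For $1\le j\le k-2$,
\[
 H^{-js}\sum_{|\vh_1|,\ldots,|\vh_j|\le H}H^{-\rk\Lambda(\vh_1,\ldots,\vh_j,\,\cdot\,,\ldots,\,\cdot\,)}\ll H^{-\rk\Lambda}.
\]
\item[(iii)] $\rk\Gamma_\va\ge K$ for all $\va\in\Z^r\setminus\{\mathbf0\}$.
\end{itemize}
\end{lemma}
\begin{proof}
An affine variety of dimension $D$, the sum of the degrees of whose components is bounded, has $O(H^D)$ integer points of norm at most $H$. This gives (i).

The variety $Z(\Lambda(\vh_1,\ldots,\vh_j,\cdot,\ldots,\cdot))$ is the fibre of $Z(\Lambda)$ over $(\vh_1,\ldots,\vh_j)$. So the set over which it has codimension $t$ has codimension at least $\rk\Lambda-t$ in $\C^{js}$. As $\Lambda$ varies, these sets form a constructible family, and hence their Zariski closures have bounded degree. Each of the $O(1)$ values of $t$ therefore contributes $O(H^{-\rk\Lambda})$ to (ii).

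For (iii) we argue as in \cite[Lemma 3]{D}. The cone $Z(\Gamma_\va)$ meets the diagonal $\vx_1=\ldots=\vx_{d-1}$ in a copy of $V_\va^*$, so $\dim Z(\Gamma_\va)\le(d-2)s+\dim V_\va^*$.
\end{proof}

Let $M(\va;H)$ count the integer points of norm at most $H$ on $Z(\Gamma_\va)$. In this section and the next, all we assume is that for some $K'>0$
\begin{equation}\label{count}
 M(\va;H)\ll H^{(d-1)s-K'}\qquad(\va\in\Z^r\setminus\{\mathbf0\},\ H\ge1),
\end{equation}
uniformly in $\va$. By Lemma \ref{geometry} this holds with $K'=K$.

The major arcs $\M(Q)$ consist of the points $\va/q+P^{-d}\vxi\in\T^r$ with $\va\in\Z^r$, $1\le q\le Q$, $(a_1,\ldots,a_r,q)=1$ and $|\vxi|\le Q$. We need a weak consequence of \cite[Lemma 2]{D}, and recall the argument.

\begin{lemma}\label{minor}
Fix $\Delta\in(0,1]$. Then $S(\al)\ll P^{-\delta}$ for $\al\notin\M(P^\Delta)$.
\end{lemma}
\begin{proof}
Apply Lemma \ref{weyl} to $\al\cdot\vF$ with $H=P^{\Delta/(rd)}$. Each tuple counted by $N$ and each $j$ give a vector $\mathbf v\in\Z^r$, with $v_i=\Gamma_{\ve_i}(\vx_1,\ldots,\vx_{d-1},\ve_j)$. It satisfies $|\mathbf v|\ll H^{d-1}$ and $\|\al\cdot\mathbf v\|<H^{d-1}P^{-d}$. If $r$ of these vectors were linearly independent, Cramer's rule would give $1\le q\ll H^{r(d-1)}$ and $\va\in\Z^r$ with $|q\al-\va|\ll H^{r(d-1)}P^{-d}$. Then $\al$ would lie in $\M(P^\Delta)$. So all the $\mathbf v$ are orthogonal to some $\va\in\Z^r\setminus\{\mathbf0\}$. Hence $N\le M(\va;H)$, and \eqref{count} completes the proof.
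\end{proof}

The next lemma is the source of the linear dependence on $r$.

\begin{lemma}\label{packing}
Put $\nu=4r(d-1)2^{d-1}/K'$. For $0<\lambda\le1$ we have
\[
 \meas\{\al\in\T^r:|S(\al)|>\lambda\}\ll P^{-rd+\eps}\lambda^{-\nu}.
\]
\end{lemma}
\begin{proof}
Let $1\le H\le P$, and put $V=H^{d-1}$ and $q=\lfloor P^d/V\rfloor$. Let $\va\in\Z^r$ with $0<|\va|\le cq/V$. For any $\al$ we have
\[
 S(\al+\va/q)\overline{S(\al)}=P^{-2s}\sum_{|\vz|\le2P}\ \sum_{\vx\in P\B\cap(P\B-\vz)}
 e\big(q^{-1}\va\cdot\vF(\vx)+g_\vz(\vx)\big),
\]
where $g_\vz(\vx)=\al\cdot(\vF(\vx)-\vF(\vx+\vz))$ has degree less than $d$. Apply Lemma \ref{weyl} to the inner sum. A tuple counted by $N$ satisfies
\[
 \|q^{-1}\Gamma_\va(\vx_1,\ldots,\vx_{d-1},\ve_j)\|<VP^{-d}\le q^{-1}\qquad(1\le j\le s).
\]
So the integers $\Gamma_\va(\vx_1,\ldots,\vx_{d-1},\ve_j)$ are divisible by $q$. By \eqref{size} they are at most $q/2$ in absolute value, so they vanish. Thus $N\le M(\va;H)$, and \eqref{count} gives
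\[
 S(\al+\va/q)\overline{S(\al)}\ll P^\eps H^{-K'/2^{d-1}}.
\]
Consequently, for a large constant $C\ge1$, the set
\[
 E=\{\al\in\T^r:|S(\al)|>CP^\eps H^{-K'/2^d}\}
\]
never contains both $\al$ and $\al+\va/q$. The translates $E+\va/q$ with $0\le a_i\le cq/V$ are therefore pairwise disjoint. There are at least $(cq/V)^r$ of them, so
\[
 \meas E\ll(V/q)^r\ll P^{-rd}H^{2r(d-1)}.
\]
The bound $\meas E\ll P^{-rd}H^{2r(d-1)}$ is trivial for $H>P$, so it holds for all $H\ge1$. It remains to choose $H$ with $CP^\eps H^{-K'/2^d}=\lambda$.
\end{proof}

\section{Birch's Theorem with a linear bound}\label{seclinear}
Put
\[
 S_{\va,q}=q^{-s}\sum_{\vx\bmod q}e(\va\cdot\vF(\vx)/q),\qquad
 J(\vxi)=\int_\B e(\vxi\cdot\vF(\vx))\,d\vx.
\]
Then $\mathfrak J=\int_{\R^r}J(\vxi)\,d\vxi$ and $\mathfrak S=\sum_{q\ge1}\sum_\va S_{\va,q}$, where $\va$ runs modulo $q$ subject to $(a_1,\ldots,a_r,q)=1$.

Suppose that a set $\mathfrak D\subset\T^r$ and a fixed $\nu<1$ satisfy
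\begin{equation}\label{level}
 \meas\{\al\in\mathfrak D:|S(\al)|>\lambda\}\ll P^{-rd+\eps}\lambda^{-\nu}\qquad(0<\lambda\le1).
\end{equation}
A dyadic dissection according to the size of $|S(\al)|$ then gives
\begin{equation}\label{dyadic}
 \int_{\al\in\mathfrak D,\ |S(\al)|\le\lambda}|S(\al)|\,d\al\ll P^{-rd+\eps}\lambda^{1-\nu}\qquad(0<\lambda\le1).
\end{equation}

\begin{lemma}\label{major}
Fix $0<\Delta\le1/(2r+4)$, and suppose that \eqref{level} holds for $\mathfrak D=\M(P^\Delta)$ and some $\nu<1$. Then $\mathfrak J$ and $\mathfrak S$ converge absolutely, and
\[
 \int_{\M(P^\Delta)}S(\al)\,d\al=\mathfrak J\mathfrak SP^{-rd}+O(P^{-rd-\delta}).
\]
\end{lemma}
\begin{proof}
Put $Q=P^\Delta$. The arcs forming $\M(Q)$ are disjoint and have total measure $O(Q^{2r+1}P^{-rd})$. Splitting into residue classes modulo $q$ and comparing sums with integrals, as in \cite[Lemma 5.1]{B}, we find on these arcs that
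\[
 S(\va/q+P^{-d}\vxi)=S_{\va,q}J(\vxi)+O(Q^2/P).
\]
The error term integrates to $O(P^{-rd}Q^{-1})$. Now let
\[
 U(Q)=\sum_{q\le Q}\sum_\va|S_{\va,q}|\int_{|\vxi|\le Q}|J(\vxi)|\,d\vxi.
\]
By Lemma \ref{minor} with $\Delta/2$ in place of $\Delta$, and by \eqref{dyadic},
\[
 U(Q)-U(Q^{1/2})=P^{rd}\int_{\M(Q)\setminus\M(Q^{1/2})}|S(\al)|\,d\al+O(Q^{-1})\ll Q^{-\delta}.
\]
This holds for all large $Q$. Summing it over $Q^2,Q^4,\ldots$ shows that $U(\infty)$ is finite and that $U(\infty)-U(Q)\ll Q^{-\delta}$. Since $S_{\mathbf0,1}=1$ and $J(\mathbf0)>0$, both $\mathfrak J$ and $\mathfrak S$ converge absolutely. Moreover the product of their truncations at $Q$ is $\mathfrak J\mathfrak S+O(Q^{-\delta})$, which proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorems \ref{linear} and \ref{hinv}]
Suppose that \eqref{count} holds with $K'>4r(d-1)2^{d-1}$. Lemma \ref{packing} gives \eqref{level} for $\mathfrak D=\T^r$ with $\nu<1$. Take $\Delta=1/(2r+4)$. By Lemma \ref{minor} and \eqref{dyadic}, the integral of $|S|$ outside $\M(P^\Delta)$ is $O(P^{-rd-\delta})$. Lemma \ref{major} now yields \eqref{HL} and the absolute convergence.

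For Theorem \ref{linear} we take $K'=K$. For Theorem \ref{hinv} we use Proposition III of \cite{S} for the single form $\va\cdot\vF$. It gives
\[
 M(\va;H)\ll H^{(d-1)s-h(\va\cdot\vF)/\varphi(d)}
\]
with a constant depending only on $s$ and $d$; the cubic case is Lemma 3 of \cite{DL}. So we may take $K'=\min_{\va\ne\mathbf0}h(\va\cdot\vF)/\varphi(d)$.
\end{proof}

\section{Differencing along progressions}\label{secbox}
We collect some properties of Gowers box norms. For $f:\Z^s\to\C$ put $\partial_\vh f(\vx)=f(\vx+\vh)\overline{f(\vx)}$. These operators commute. Let $\vu=(u_1,\ldots,u_k)$ be a tuple of positive integers not exceeding $P$, where $0\le k\le d$. For $f$ of finite support, define $\|f\|_\vu\ge0$ by
\[
 \|f\|_\vu^{2^k}=N_\vu^{-1}\Big|\sum_{\vh_1\in u_1\Z^s}\cdots\sum_{\vh_k\in u_k\Z^s}\sum_{\vx}\partial_{\vh_1}\cdots\partial_{\vh_k}f(\vx)\Big|,
 \qquad N_\vu=P^s\prod_{l=1}^k\Big(\frac P{u_l}\Big)^s.
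\]
The identity
\begin{equation}\label{classes}
 \sum_{\vh\in u\Z^s}\sum_\vx f(\vx+\vh)\overline{g(\vx)}
 =\sum_{\vy\bmod u}\Big(\sum_{\vx\equiv\vy}f(\vx)\Big)\overline{\Big(\sum_{\vx\equiv\vy}g(\vx)\Big)}
\end{equation}
shows that for $k\ge1$ the sum in the definition is non-negative. Its summand is a product of $2^k$ copies of $f$ or $\overline f$, evaluated at $\vx+\sum_l\omega_l\vh_l$ for $\omega\in\{0,1\}^k$. If these copies of $f$ are replaced by different functions $f_\omega$, the sum is at most $N_\vu\prod_\omega\|f_\omega\|_\vu$ in absolute value. This is the Gowers--Cauchy--Schwarz inequality, obtained by applying \eqref{classes} and Cauchy's inequality once for each $l$. As usual it implies the triangle inequality for $\|\cdot\|_\vu$; compare \cite[Appendix B]{GT}.

The value of $\|f\|_\vu$ does not depend on the order of the $u_l$. Nor does it change when $f$ is multiplied by a function of modulus $1$ that is periodic modulo one of the $u_l$.

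\begin{lemma}\label{box}
Let $k\ge1$, and let $f,g$ be supported in $|\vx|\le AP$ for a constant $A\ge1$.
\begin{itemize}
\item[(i)] Let $\vu'=(u_1,\ldots,u_{k-1})$, let $\psi$ be periodic modulo $u_k$, and let $\chi$ be the indicator function of $|\vx|\le2dAP$. Then
\[
 \|f\psi\|_{\vu'}\ll\big\||\psi|^2\chi\big\|_{\vu'}^{1/2}\,\|f\|_\vu.
\]
In particular $\|f\|_{\vu'}\ll\|f\|_\vu$.
\item[(ii)] We have $\|f\|_\vu\|g\|_\vu\ll\max_{\vz\in\Z^s}\big\|f\,\overline{g(\,\cdot+\vz)}\big\|_\vu$.
\item[(iii)] Let $n_l$ be a positive multiple of $u_l$, and let $1\le H_l\le P/n_l$. Then
\[
 \|f\|_\vu^{2^k}\ll(H_1\cdots H_k)^{-s}\sum_{|\vh_1|\le H_1}\cdots\sum_{|\vh_k|\le H_k}
 \Big|P^{-s}\sum_\vx\partial_{n_1\vh_1}\cdots\partial_{n_k\vh_k}f(\vx)\Big|.
\]
\end{itemize}
\end{lemma}
\begin{proof}
(i) Write $\partial=\partial_{\vh_1}\cdots\partial_{\vh_{k-1}}$, and let $\sum'$ run over $\vh_l\in u_l\Z^s$ with $|\vh_l|\le2AP$ for $l<k$. Then
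\[
 N_{\vu'}\|f\psi\|_{\vu'}^{2^{k-1}}=\Big|{\sum}'\sum_{\vy\bmod u_k}\partial\psi(\vy)\sum_{\vx\equiv\vy}\partial f(\vx)\Big|.
\]
By Cauchy's inequality and \eqref{classes}, the square of this is at most $WN_\vu\|f\|_\vu^{2^k}$, where $W=\sum'\sum_{\vy\bmod u_k}|\partial\psi(\vy)|^2$. Each residue class has $\gg(P/u_k)^s$ representatives with $|\vy|\le P$, and at these $\partial\chi(\vy)=1$. By positivity,
\[
 W\ll(u_k/P)^sN_{\vu'}\big\||\psi|^2\chi\big\|_{\vu'}^{2^{k-1}}.
\]
Since $N_\vu=(P/u_k)^sN_{\vu'}$, the claim follows.

(ii) Multiply the sum defining $\|f\|_\vu$ by the conjugate of that defining $\|g\|_\vu$, and write the variables of the second sum as $\vx+\vz$ and $\vh_l+\vt_l$. Only $O(N_\vu)$ tuples $(\vz,\vt_1,\ldots,\vt_k)$ contribute. For each of them, apply the Gowers--Cauchy--Schwarz inequality to the functions $f_\omega(\vx)=f(\vx)\overline{g(\vx+\vz+\sum_l\omega_l\vt_l)}$.

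(iii) Let $u\mid n$ and $1\le H\le P/n$. The sum of $g$ over a class modulo $u$ is unchanged if $g(\vx)$ is replaced by the mean of $g(\vx+n\vt)$ over the integer points $\vt\in[0,H]^s$. This mean is supported in $|\vx|\ll P$. So \eqref{classes} and Cauchy's inequality give
\[
 (u/P)^s\sum_{\vh\in u\Z^s}\sum_\vx\partial_\vh g(\vx)\ll\sum_{|\vh|\le H}\mu(\vh)\sum_\vx\partial_{n\vh}g(\vx),
\]
where $0\le\mu(\vh)\le H^{-s}$ and both sides are non-negative. Apply this to $\vh_1,\ldots,\vh_k$ in turn. This is legitimate because at each stage the other variables carry non-negative weights. Taking absolute values at the end proves (iii).
\end{proof}

\section{Systems of forms of large degree}\label{seclarge}
From now on we assume the hypotheses of Theorem \ref{large}. Put
\[
 w=\lceil2\log_2d\rceil,\quad L=d-w,\quad\eta=2^{1-w},\quad\gamma=d\eta,\quad\tau=2^dr/K.
\]
Since $d\ge21$, we have $L\ge3$, $\gamma\le2/d$ and $3w+14\le5d/2$. Define
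\[
 \nu_0=(w+1)(2+\gamma)\tau,\qquad\nu_1=(3+\gamma)\tau,\qquad\nu=\nu_0+\tfrac14(L+10)\nu_1.
\]
Then
\[
 4\nu/\tau=3d+5w+38+\gamma(d+3w+14)\le3d+10\log_2d+50,
\]
so $\nu<1$. In particular $\nu_0<1$ and $\nu_1<1$.

Choose distinct primes $p_1,\ldots,p_L\in[P^\eta/2,P^\eta]$, and put
\[
 m_l=p_l^{1/\eta-1},\qquad m=m_1\cdots m_L,\qquad G_l=(m_l^{-1}\Z/\Z)^r\subset\T^r.
\]
Thus $P^{1-\eta}\ll m_l\le P^{1-\eta}$. For $I\subset\{1,\ldots,L\}$ let $G_I$ be the direct sum of the $G_l$ with $l\in I$, and let $G$ be the sum of all of them. Each $\al\in\T^r$ is uniquely of the form $\ka+\vb$, with $\ka\in[0,1/m)^r$ and $\vb=\vb_1+\ldots+\vb_L\in G$.

Let $\vu(I)$ be the $L$-tuple with $u_l=1$ for $l\in I$ and $u_l=m_l$ otherwise. Set
\[
 f_{\al}(\vx)=\mathbf1_{P\B}(\vx)\,e(\al\cdot\vF(\vx)),\qquad T_I(\al)=\|f_{\al}\|_{\vu(I)}.
\]
The function $T_I$ is continuous, and it is invariant under $G_l$ for each $l\notin I$. By Lemma \ref{box}(i),
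\begin{equation}\label{dominate}
 S(\al)\ll T_I(\al)\ll1.
\end{equation}

We first prove analogues of Lemma \ref{packing} for the $T_I$. In the next two lemmas $\B$ may be any fixed box, not necessarily inside $[-1,1]^s$. For $H\ge1$ put
\[
 H_l=H^\eta\quad(1\le l\le L),\qquad H_l=H^{2^{l+1-d}}\quad(L\le l\le d-2),\qquad R=H^{2+\gamma}.
\]
The two definitions of $H_L$ agree, and $HH_1\cdots H_{d-2}\le R$. Call $n$ \emph{admissible for $I$} if $n=n_1\cdots n_{d-2}$ with positive integers $n_l\le P/H_l$, where $m_l\mid n_l$ for all $l\in\{1,\ldots,L\}\setminus I$.

\begin{lemma}\label{repel}
Let $1\le H\le P$, and let $n$ be admissible for $I$. Let $q,v$ be coprime integers with $1\le q\le P^2/H$, and let $\va\in\Z^r$ with $0<|\va|\le cq/R$. If $n(\al-\al')=v\va/q$ in $\T^r$, then
\[
 \min\{T_I(\al),T_I(\al')\}\le CP^\eps H^{-K/2^d},
\]
where $C\ge1$ is a constant.
\end{lemma}
\begin{proof}
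Let $f=f_{\al}\overline{f_{\al'}(\,\cdot+\vz)}$. By Lemma \ref{box}(ii) it suffices to prove that
\begin{equation}\label{goal}
 \|f\|_{\vu(I)}\ll P^\eps H^{-K/2^{d-1}}
\end{equation}
uniformly in $\vz$. The function $f$ is the restriction to a box of $e((\al-\al')\cdot\vF+g)$, where $\deg g<d$. For integer vectors with $|\vh_l|\le H_l$, write
\[
 S_j=\Big|P^{-s}\sum_\vx\partial_{n_1\vh_1}\cdots\partial_{n_j\vh_j}f(\vx)\Big|,\qquad
 K_j=\rk\Gamma_\va(\vh_1,\ldots,\vh_j,\cdot,\ldots,\cdot).
\]
We claim that
\begin{equation}\label{descent}
 S_j\ll P^\eps H_j^{-K_j}\qquad(L\le j\le d-2).
\end{equation}

The sum $S_{d-2}$ is a quadratic exponential sum over a box. Its bilinear form is congruent modulo $1$ to $vq^{-1}\Gamma_\va(\vh_1,\ldots,\vh_{d-2},\cdot,\cdot)$. Apply Lemma \ref{weyl} with $k=2$. Since $HP^{-2}\le q^{-1}$ and $(v,q)=1$, for each $\vx$ counted by $N$ the integers $\Gamma_\va(\vh_1,\ldots,\vh_{d-2},\vx,\ve_i)$ are divisible by $q$. By \eqref{size} their absolute values are at most $(2c)^{-1}|\va|R\le q/2$, so they vanish. Lemma \ref{geometry}(i) now gives $S_{d-2}^2\ll P^\eps H^{-K_{d-2}}$. This is \eqref{descent} for $j=d-2$.

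Suppose that \eqref{descent} holds for some $j>L$. Use Lemma \ref{box}(iii) with $k=1$ and $u_1=1$, and then Lemma \ref{geometry}(ii), to obtain
\[
 S_{j-1}^2\ll H_j^{-s}\sum_{|\vh_j|\le H_j}S_j\ll P^\eps H_j^{-K_{j-1}}.
\]
As $H_j=H_{j-1}^2$, this proves \eqref{descent} by downward induction.

Finally, Lemma \ref{box}(iii) with $\vu=\vu(I)$ and Lemma \ref{geometry}(ii), (iii) give
\[
 \|f\|_{\vu(I)}^{2^L}\ll H_L^{-Ls}\sum_{|\vh_1|,\ldots,|\vh_L|\le H_L}S_L\ll P^\eps H^{-\eta K}.
\]
Since $\eta2^{-L}=2^{1-d}$, this is \eqref{goal}.
\end{proof}

\begin{lemma}\label{values}
Let $0<\lambda\le1$.
\begin{itemize}
\item[(i)] If $I$ has one or two elements, then uniformly in $\al$,
\[
 \#\{\vb\in G_I:T_I(\al+\vb)>\lambda\}\ll P^\eps\lambda^{-\nu_1}.
\]
\item[(ii)] We have
\[
 \meas\{\ka\in[0,1/m)^r:T_\emptyset(\ka)>\lambda\}\ll P^{-rd+\eps}\lambda^{-\nu_0}.
\]
\end{itemize}
\end{lemma}
\begin{proof}
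Define $H\ge1$ by $CP^\eps H^{-K/2^d}=\lambda$. It suffices to prove the bounds $O((HR)^r)$ in (i) and $O(P^{-rd}R^{(w+1)r})$ in (ii). Both are trivial if $H>P$, because $\#G_I\le P^{2r}$ and $m\gg P^{d-w-1}$. So let $H\le P$.

(i) Put $m_I=\prod_{l\in I}m_l$, and let $q$ be the largest divisor of $m_I$ not exceeding $P^2/H$. Either $q=m_I$ or $q>P^{2-\eta}/H$. In both cases $m_I/q\le H$. The number $n=m/m_I$ is admissible for $I$ and coprime to $q$. By Lemma \ref{repel} with $v=n$, the translates of our set by the points $\va/q$ with $0\le a_i\le cq/R$ are disjoint subsets of $G_I$. Its size is therefore $\ll(m_IR/q)^r\le(HR)^r$.

(ii) Put
\[
 q_1=\prod_{l=1}^L\Big\lfloor\frac P{m_lH_l}\Big\rfloor,\qquad
 q_j=\Big\lfloor\frac P{H_{L+j-1}}\Big\rfloor\quad(2\le j<w),\qquad
 q_w=\Big\lfloor\frac{P^2}H\Big\rfloor.
\]
Since $q_1\ll P^\gamma$, all of these lie between $1$ and $P^2/H$. Let $Q_0=m$ and $Q_j=mq_1\cdots q_j$. Then $Q_0,\ldots,Q_{w-1}$ are admissible for $\emptyset$, and $Q_w\gg P^d/R$. Consider the translates of $E=\{\al\in\T^r:T_\emptyset(\al)>\lambda\}$ by the points
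\[
 \frac{\va_1}{Q_1}+\ldots+\frac{\va_w}{Q_w},\qquad\va_j\in\Z^r\cap[0,cq_j/R]^r.
\]
Let $\bet$ be the difference of the points given by two distinct tuples, and let $j$ be the largest index with $\va_j\ne\va_j'$. Then $Q_{j-1}\bet=(\va_j-\va_j')/q_j$ in $\T^r$. By Lemma \ref{repel} the translates are pairwise disjoint. Hence
\[
 \meas E\ll\prod_{j=1}^w(R/q_j)^r\ll m^rP^{-rd}R^{(w+1)r}.
\]
As $E$ is invariant under $G$, its part in $[0,1/m)^r$ has measure $m^{-r}\meas E$.
\end{proof}

By a \emph{product set} we mean a set $A_1+\ldots+A_L\subset G$ with factors $A_l\subset G_l$. When $S$ is summed over such a set, there is square root cancellation in all but two of the factors.

\begin{lemma}\label{product}
Let $A$ be a product set whose factors have at most $X$ elements each, where $X\ge1$. Suppose that $\#I\le2$, and that $T_I(\ka+\vb)\le\lambda$ for all $\vb\in A$. Then
\[
 \sum_{\vb\in A}S(\ka+\vb)\ll P^\eps X^{(L+2)/2}\lambda.
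\]
\end{lemma}
\begin{proof}
We may assume that $A$ is not empty. Fix $\vb_l\in A_l$ for $l\in I$, and put $\al=\ka+\sum_{l\in I}\vb_l$. Then $T_I(\al)\le\lambda$. The sum over the remaining components is
\[
 \Sigma=P^{-s}\sum_\vx f_{\al}(\vx)\prod_{l\notin I}\psi_l(\vx),\qquad
 \psi_l(\vx)=\sum_{\vb_l\in A_l}e(\vb_l\cdot\vF(\vx)).
\]
As $\psi_l$ is periodic modulo $m_l$, Lemma \ref{box}(i) removes these factors one at a time. Removing $\psi_l$ costs the square root of a norm of $|\psi_l|^2\chi$, where $\chi$ is the indicator function of $|\vx|\le2dP$. That norm is formed with the moduli $m_i$ of the factors already removed, and these all occur in $\vu(\{l\})$. At the end we are left with the norm of $f_{\al}$ formed with all $m_l$ for $l\notin I$. Enlarging the tuples by the last assertion of Lemma \ref{box}(i), we get
\[
 \Sigma\ll T_I(\al)\prod_{l\notin I}\big\||\psi_l|^2\chi\big\|_{\vu(\{l\})}^{1/2}.
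\]
Each element of $G_l$ is a difference of two elements of $A_l$ in at most $X$ ways. Expanding $|\psi_l|^2$ and using the triangle inequality therefore gives
\[
 \big\||\psi_l|^2\chi\big\|_{\vu(\{l\})}\le X\sum_{\vb\in G_l}\big\|\chi\,e(\vb\cdot\vF)\big\|_{\vu(\{l\})}.
\]
The summand is $T_{\{l\}}(\vb)$, formed with the box $[-2d,2d]^s$. It is $O(1)$, so by Lemma \ref{values}(i) and $\nu_1<1$ the sum is $O(P^\eps)$. Thus $\Sigma\ll P^\eps X^{(L-\#I)/2}\lambda$. There are at most $X^{\#I}$ choices for $\al$, and the lemma follows.
\end{proof}

Lemma \ref{values}(i) gives the same bound for a pair of components as for one. The following partition uses this to confine each component to about the square root of that number of values.

\begin{lemma}\label{partition}
Let $0<\lambda\le1$, $X=\lambda^{-\nu_1/2}$ and $\ka\in[0,1/m)^r$. Then $G$ can be partitioned into $O(P^\eps X^2)$ product sets, each labelled \emph{thin} or \emph{minor}, with the following properties.
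\begin{itemize}
\item[(i)] Thin sets occur only if $T_\emptyset(\ka)>\lambda$, and each of their factors has $O(P^\eps X)$ elements.
\item[(ii)] For each minor set $A$ there is an $I$ with $\#I\le2$ such that $T_I(\ka+\vb)\le\lambda$ for all $\vb\in A$.
\end{itemize}
\end{lemma}
\begin{proof}
If $T_\emptyset(\ka)\le\lambda$, we take $G$ itself as a minor set, with $I=\emptyset$.

Otherwise form a graph on the disjoint union of the $G_l$. For $l\ne l'$, join $\vb_l\in G_l$ to $\vb_{l'}\in G_{l'}$ if $T_{\{l,l'\}}(\ka+\vb_l+\vb_{l'})>\lambda$. By Lemma \ref{values}(i) there are $O(P^\eps X^2)$ edges. Call a vertex \emph{heavy} if it has more than $X$ neighbours, \emph{isolated} if it has none, and \emph{light} otherwise. There are $O(P^\eps X)$ heavy and $O(P^\eps X^2)$ light vertices.

The points $\vb\in G$ all of whose components are heavy form one thin set. Classify the other points by the least $l$ for which $\vb_l$ is not heavy. For given $l$, those with $\vb_l$ isolated form one minor set, with $I=\{l,l'\}$ for any $l'\ne l$.

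Those with $\vb_l$ light we classify further, by the value of $\vb_l$ and by the set of $l'\ne l$ for which $\vb_{l'}$ is a neighbour of $\vb_l$. This gives $O(P^\eps X^2)$ classes, each of them a product set. If all the other components are neighbours of $\vb_l$, every factor has at most $X$ elements, and we label the class thin. If some $\vb_{l'}$ is not a neighbour, we label it minor, with $I=\{l,l'\}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{large}]
Let $\N(\lambda)\subset\T^r$ be the set of all $\ka+\vb$ for which $\vb$ lies in a thin set of the partition just constructed. It is measurable, since the partition is determined by finitely many inequalities involving continuous functions of $\ka$. By Lemma \ref{values}(ii) and Lemma \ref{partition},
\begin{equation}\label{Nmeasure}
 \meas\N(\lambda)\ll P^{-rd+\eps}\lambda^{-\nu_0}X^{L+2}\le P^{-rd+\eps}\lambda^{-2}.
\end{equation}
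By \eqref{dominate}, we also have
\begin{equation}\label{outside}
 S(\al)\ll\lambda\qquad(\al\notin\N(\lambda)).
\end{equation}

Let $\mathfrak E$ be either $\N(\lambda)\setminus\N(\lambda/2)$ or $\N(\lambda/2)\setminus\N(\lambda)$. For given $\ka$, the set of $\vb$ with $\ka+\vb\in\mathfrak E$ is empty unless $T_\emptyset(\ka)>\lambda/2$. It is a disjoint union of $O(P^\eps X^4)$ intersections of a thin set from one partition with a minor set from the other. Each such intersection is a product set with factors of size $O(P^\eps X)$, and Lemma \ref{product} applies to it. Integrating over $\ka$ by means of Lemma \ref{values}(ii), we obtain
\[
 \int_{\mathfrak E}S(\al)\,d\al\ll P^{-rd+\eps}\lambda^{-\nu_0}X^{4+(L+2)/2}\lambda=P^{-rd+\eps}\lambda^{1-\nu}.
\]
So the integrals of $S$ over $\N(\lambda)$ and $\N(\lambda/2)$ differ by $O(P^{-rd+\eps}\lambda^{1-\nu})$. By \eqref{outside}, the integral over $\N(2^{-j}\lambda)$ tends to that over $\T^r$ as $j\to\infty$. Summing a geometric series gives
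\begin{equation}\label{complement}
 \int_{\T^r\setminus\N(\lambda)}S(\al)\,d\al\ll P^{-rd+\eps}\lambda^{1-\nu}.
\end{equation}

Now let $\Delta=\min\{\eta/2,1/(2r+4)\}$ and $\M=\M(P^\Delta)$. We claim that distinct points of $\M$ have distinct components $\ka$. Suppose that $\va/q+\bet$ and $\va'/q'+\bet'$ differ by an element of $G$, where $q,q'\le P^\Delta$ and $|\bet|,|\bet'|\le P^{\Delta-d}$. Since
\[
 m|\bet-\bet'|\le2P^{\Delta-w}<1/(qq'),
\]
we must have $\bet=\bet'$ and $m(\va/q-\va'/q')\in\Z^r$. The primes $p_l$ exceed $P^\Delta$, so $m$ is coprime to $qq'$, and the two points coincide. This proves the claim.

The map $\al\mapsto\ka$ is a piecewise translation, so it preserves the measure of subsets of $\M$. Hence \eqref{dominate} and Lemma \ref{values}(ii) give \eqref{level} for $\mathfrak D=\M$. By Lemma \ref{major}, $\mathfrak J$ and $\mathfrak S$ converge absolutely, and $\M$ supplies the main term in \eqref{HL}.

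It remains to bound the integral outside $\M$. With $\N=\N(\lambda)$ we have
\[
 \int_{\T^r\setminus\M}S=\int_{\T^r\setminus\N}S-\int_{\M\setminus\N}S+\int_{\N\setminus\M}S.
\]
Let $\delta$ be as in Lemma \ref{minor}, and take $\lambda=P^{-\delta/3}$. The first integral on the right is bounded by \eqref{complement}, the second by \eqref{outside} and \eqref{dyadic}, and the third by Lemma \ref{minor} and \eqref{Nmeasure}. The total is
\[
 \ll P^{-rd+\eps}\big(\lambda^{1-\nu}+P^{-\delta}\lambda^{-2}\big)\ll P^{-rd-(1-\nu)\delta/3+\eps}.
\]
Taking $\eps$ small enough completes the proof.
\end{proof}

\end{document}
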